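\documentclass[12pt,a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Gradings, Witt vectors and the MIP]{Gradings, Witt vectors and the modular isomorphism problem for $p$-groups of maximal nilpotency class}
\author{Claude}
\date{Autonomous unpublished manuscript}

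\begin{document}

\begin{abstract}
Let $p$ be any prime and let $K$ be any field of characteristic $p$. We prove that every finite $p$-group $G$ of maximal nilpotency class is determined by its group algebra $KG$. It follows that the $A_\infty$-algebra $H^*(BG;\F_p)$ distinguishes $BG$ from the classifying spaces of all other finite $p$-groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $p$ and let $G$ be a finite $p$-group. If $H$ is a group with $KG\cong KH$, must $H$ be isomorphic to $G$? This is the modular isomorphism problem (see \cite{Margolis} for a survey). There are counterexamples for $p=2$ \cite{GMR}, and the question is open for odd $p$. Here we study it for the groups of maximal nilpotency class, that is, of order $p^n$ and class $n-1$.

For $p=2$ these are the dihedral, quaternion and semidihedral groups, and the answer is positive by the work of J.F.~Carlson \cite{Carlson} and C.~Bagi\'nski \cite{Baginski}. A.~Ruiz and A.~Viruel \cite{RV} recovered the case $K=\F_2$ from a uniqueness theorem for $BG$ in terms of Massey products.

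Much less is known for odd $p$. Over $\F_p$ the answer is positive for the groups of maximal class and order at most $p^{p+1}$ with an abelian maximal subgroup (Bagi\'nski and A.~Caranti \cite{BC}), and for those of order $p^5$ (M.~Salim and R.~Sandling \cite{SS}). A recent preprint of D.~Tuzzolo \cite{Tuzzolo} covers, also over $\F_p$, all groups of exponent $p$ and class less than $p$. Most, but not all, $3$-groups of maximal class were treated by Bagi\'nski and J.~Kurdics \cite{BK}, and over arbitrary fields by L.~Margolis and T.~Sakurai \cite{MS}. For general $p$ the groups of maximal class have not been classified, so there is no list along which to compare invariants. We give an argument that needs no classification, and obtain:

\begin{theorem}\label{main}
Let $p$ be a prime, $K$ a field of characteristic $p$ and $G$ a finite $p$-group of maximal nilpotency class. If $H$ is a group such that $KG\cong KH$ as $K$-algebras, then $G\cong H$.
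\end{theorem}
\begin{proof}
The case $p=2$ is proved in \cite{Baginski}, and the case $|G|\leq p^3$ is part of Drensky's theorem on groups whose center has index at most $p^2$ \cite{Drensky}. Both results hold over all fields (see \cite[Section 2]{MS}). So let $p$ be odd and $|G|\geq p^4$. An isomorphism $KG\cong KH$ is a solution in $K$ of a system of polynomial equations over $\F_p$. By the Nullstellensatz we may assume that $K=\overline{\F}_p$, and this case is Theorem \ref{theoremOdd}.
\end{proof}

The proof of Theorem \ref{theoremOdd} has three steps. We first find a large normal subgroup $R\leq G$ of class at most $2$, and show that the elements of $H$ can be made homogeneous for the $G/R$-grading of a suitable quotient of $KG$. Next we embed $H$ in the group obtained from $G$ by extending the scalars of $R$ to the Witt vectors. There $G$ and $H$ are the fixed groups of two Frobenius maps, and the last step is to prove that these two maps are conjugate.

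In \cite{RV} a statement about group algebras is deduced from one about classifying spaces. We can go in the opposite direction if we record Massey products by means of the $A_\infty$-structure on cohomology.

\begin{corollary}
Let $G$ and $H$ be finite $p$-groups, with $G$ of maximal nilpotency class. If $H^*(BG;\F_p)\cong H^*(BH;\F_p)$ as $A_\infty$-algebras, then $BG\simeq BH$.
\end{corollary}
\begin{proof}
The augmented cochain algebras of $BG$ and $BH$ are quasi-isomorphic. For every finite $p$-group $P$, the algebra $\operatorname{Ext}_{C^*(BP;\F_p)}(\F_p,\F_p)$ is isomorphic to $\F_pP$ \cite[4.22]{DGI}. Hence $\F_pG\cong\F_pH$, and Theorem \ref{main} applies.
\end{proof}

Several classical tools enter the proof: the centralizer decomposition of the derivations of a group algebra, Baer's Lie ring of a group of class $2$ \cite{Baer}, the integral logarithm of R.~Oliver and M.~Taylor \cite{Oliver}, Cartier's identity for logarithmic derivatives, the Cayley transform and Lang's theorem \cite{Lang}. The idea of retracting a unit group onto a group basis goes back at least to \cite{PS}. Derivations and their truncated exponentials are also used, in a different way, in \cite{Tuzzolo}. Our argument relies on the structure theory of Section \ref{sec:groups}, and it does not settle the problem for arbitrary $p$-groups of odd order.

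\medskip
\noindent\emph{Organization of the paper:} Section \ref{sec:pairs} introduces admissible pairs of subgroups and describes the derivations of the group algebra when such a pair exists. Section \ref{sec:groups} constructs an admissible pair in a group of maximal class. Section \ref{sec:gradings} makes $H$ homogeneous, and Section \ref{sec:uniqueness} completes the proof. Two computations used in Section \ref{sec:uniqueness} are left to the appendices: a retraction of the unit group in Appendix \ref{app:retraction}, and a rationality property of commutators in Appendix \ref{app:cartier}.

\medskip
\noindent\emph{Notation:} From now on $p$ is odd and $k=\overline{\F}_p$. We write $\varepsilon$ for augmentations and $J$ for the radical of $kG$. Group algebras of $p$-groups over $k$ are local, so algebra maps between their quotients preserve $\varepsilon$. We put $[x,y]=xyx^{-1}y^{-1}$ in a group, and $\ad(a)(b)=ab-ba$ and $\Ad(u)(b)=ubu^{-1}$ in an algebra. The ring $W$ is the union of the rings of Witt vectors of the finite subfields of $k$, and $F$ is its Frobenius automorphism. Finally, we fix the integers
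$$
t=\max\{2,p-2\},\qquad s=pt .
$$

\section{Admissible pairs: definition and properties}\label{sec:pairs}

In this section $G$ is an arbitrary finite $p$-group.

\begin{definition}\label{defAdmissible}
A pair $(E,R)$ of normal subgroups of $G$ is \emph{admissible} if $E$ is elementary abelian, $[R,R]\leq E\leq Z(R)$, and every $g\in G\setminus R$ satisfies one of the following conditions:
\begin{enumerate}[\rm (a)]
\item $p\geq5$ and $g$ does not centralize $E$;
\item $p\geq5$ and there are $x\in Z(R)$ and $y\in R$ such that $[x,g]$ and $[y,g]$ generate a subgroup of order $p^2$ of $E$;
\item $p=3$, $|E|=9$ and there are $x\in E$ and $y\in R$ such that $[x,g]$ and $[y,g]$ generate $E$.
\end{enumerate}
\end{definition}

Fix an admissible pair. The set $R$ is a Lie ring $\rr$, with sum $x+y=xy[x,y]^{-1/2}$ and the group commutator as bracket \cite{Baer}. The group law is recovered as
\begin{equation}\label{baer}
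xy=x+y+\tfrac12[x,y].
\end{equation}
Note that $px=x^p$, and that $p\rr$ is central because $[R,R]$ has exponent dividing $p$.

\begin{definition}
We call $R$ \emph{balanced} if the additive group of $\rr$ is either elementary abelian, or isomorphic to $(\Z/p^{d+1})^a\oplus(\Z/p^d)^b$ with $d\geq1$, $a\geq1$ and $a+b\leq p-1$.
\end{definition}

\subsection{The filtration}
Let $\mm$ be the radical of $kE$. If $e_1,e_2,\dots$ is a basis of $E$, then $kE$ is the polynomial algebra on the $e_i-1$ modulo their $p$-th powers. So if $X=e-1$ with $1\neq e\in E$, then for $w\in kE$ and $j\leq p-1$ we have
\begin{equation}\label{cancel}
Xw\in\mm^{j+1}\ \Longrightarrow\ w\in\mm^j .
\end{equation}

Put $I=\mm\, kG$ and $A_j=kG/I^j$. We keep the names $I$ and $J$ for the images of these ideals in quotients of $kG$. If $N\geq E$ is a normal subgroup of $G$, then $A_j$ is graded by $G/N$, and a linear map is called \emph{$G/N$-graded} if it preserves each homogeneous component. A linear map \emph{has level $r$} if it sends $I^i$ into $I^{i+r}$ for all $i\geq0$. By the Leibniz rule, a derivation $D$ has level $r$ as soon as $D(G)\subset I^r$ and $D(E)\subset I^{r+1}$.

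\subsection{Derivations}
A derivation $D\colon kG\to A_j$ corresponds to the $1$-cocycle $c(z)=D(z)z^{-1}$, where $G$ acts on $A_j$ by conjugation. The projection of $c$ to the image of $kR$ is again a cocycle. We call the corresponding $G/R$-graded derivation $D_0$ the \emph{graded part} of $D$.

\begin{lemma}\label{lemmaDer}
Let $N\geq R$ be a normal subgroup of $G$, and let $D\colon kG\to A_{s-1}$ be a $G/N$-graded derivation. Then
$$
D=D_0+\ad(a)+D_1,
$$
where $D_0$ is the graded part of $D$, $a\in kN$ and $D_1$ has level $t$.
\end{lemma}
\begin{proof}
The $G$-module $A_{s-1}$ has one direct summand for each $G$-orbit of cosets $Eg$. Take $g\in N\setminus R$. We must show that the corresponding component of $c$ is cohomologous to a cocycle that sends $G$ into $I^t$ and $E$ into $I^{t+1}$.

The summand is coinduced from the module $M=(kE/\mm^{s-1})g$ over $C=\{z\in G\mid [z,g]\in E\}$. By Shapiro's lemma it is enough to prove the following claim: \emph{every cocycle $c\colon C\to M$ is cohomologous to one with $c(C)\subset\mm^tM$ and $c(E)\subset\mm^{t+1}M$.} Indeed, such a cocycle corresponds to a cocycle of $G$ with values in $I^t$. Since $E$ acts trivially on $I^t/I^{t+1}$, the latter induces a $G$-equivariant homomorphism $E\to I^t/I^{t+1}$. Its component at $Eg$ is zero, so all its components are zero.

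Identify $M$ with $kE/\mm^{s-1}$. The action of $C$ preserves the powers of $\mm$, and an element $z\in C\cap R$ acts as multiplication by $[z,g]$. Let $x$ and $y$ be as in Definition \ref{defAdmissible}; in case (a), let $x\in E$ be any element with $[x,g]\neq1$. Put $X=[x,g]-1$ and, in cases (b) and (c), $Y=[y,g]-1$. As $x\in Z(R)$, the cocycle identity gives
\begin{equation}\label{commuting}
Xc(z)=([z,g]-1)\,c(x)\qquad\text{for } z\in C\cap R.
\end{equation}
Let $U=E$ in cases (a) and (c), and $U=Z(R)\cap C$ in case (b). This is a normal subgroup of $C$ that contains $E$ and $x$. We first arrange that $c(U)\subset\mm^{t+1}$.
\begin{enumerate}[\rm (a)]
\item From $x^p=1$ we get $X^{p-1}c(x)=0$, so $c(x)\in XM+\mm^{s-p}$. Here $s-p\geq p$, so after subtracting a coboundary $c(x)\in\mm^p$. Then \eqref{commuting} and \eqref{cancel} give $c(U)\subset\mm^{p-1}=\mm^{t+1}$.
\item By \eqref{commuting}, $Yc(x)\in XM$. Applying \eqref{cancel} to $Y$ in the group algebra of $E/\langle[x,g]\rangle$, we get $c(x)\in XM+\mm^{p-1}$. After subtracting a coboundary, $c(x)\in\mm^{p-1}$. Again \eqref{commuting} and \eqref{cancel} give $c(U)\subset\mm^{p-1}$.
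\item Here $\mm^5=0$, so $M=kE$. From $X^2c(x)=0$ we get $c(x)\in XM$, and we may assume that $c(x)=0$. The element $e=[x,g]$ is central in $G$ because $|E|=9$. Therefore $Xc(e)=Yc(e)=0$, that is, $c(e)\in\mm^4$. As $E=\langle x,e\rangle$, we have $c(U)\subset\mm^4\subset\mm^{t+1}$.
\end{enumerate}
Now let $z\in C$ and $x'=z^{-1}xz\in U$. From $xz=zx'$ we obtain $Xc(z)=z\cdot c(x')-c(x)\in\mm^{t+1}$. So $c(z)\in\mm^t$ by \eqref{cancel}, and the claim follows.
\end{proof}

\section{Maximal nilpotency class $p$-groups}\label{sec:groups}

Let $G$ have maximal class and order $p^n$, with $n\geq4$. Let $P_i$, for $i\geq2$, be the $i$-th term of its lower central series, and let $P_1=C_G(P_2/P_4)$. Then $|G:P_i|=p^i$ for $1\leq i\leq n$, $Z(G)=P_{n-1}$, and every normal subgroup of index at least $p^2$ is one of the $P_i$. We use the following results of N.~Blackburn \cite{Blackburn} (see also \cite[III.14]{Huppert} and \cite[Chapter 3]{LM}):
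\begin{enumerate}[(i)]
\item If $n\leq p+1$, then $P_2$ has exponent $p$.
\item If $n\geq p+2$, then $[P_i,P_j]\leq P_{i+j+1}$ for all $i,j\geq1$. Moreover every $w\in G\setminus P_1$ satisfies $w^p\in Z(G)$, and $[w,x]\in P_{i+1}\setminus P_{i+2}$ whenever $x\in P_i\setminus P_{i+1}$ and $1\leq i\leq n-2$.
\item If $n\geq p+2$ and $x\in P_i\setminus P_{i+1}$, then $x^p\in P_{i+p-1}\setminus P_{i+p}$ for $1\leq i\leq n-p$, and $x^p=1$ for $i>n-p$.
\item If $p=3$, then $[P_1,P_1]\leq Z(G)$.
\end{enumerate}

\begin{lemma}\label{lemmaUniserial}
Let $n\geq p+2$ and $w\in G\setminus P_1$. Suppose that $R=P_j$ has class at most $2$, and let $\rr$ be its Lie ring. Then the $w$-invariant additive subgroups of $\rr$ are the $P_i$ with $i\geq j$, and $pP_i=P_{i+p-1}$. In particular $R$ is balanced.
\end{lemma}
\begin{proof}
Subgroups of $R$ are Lie subrings. If $x\in P_i\setminus P_{i+1}$ and $j\leq i\leq n-2$, then \eqref{baer} and (ii) give
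$$
wxw^{-1}-x=[w,x]+\tfrac12[[w,x],x]\in P_{i+1}\setminus P_{i+2}.
$$
This proves the first statement, and the second follows from (iii). Hence all the non-zero quotients $p^i\rr/p^{i+1}\rr$, except perhaps the last one, have order $p^{p-1}$. So $R$ is balanced.
\end{proof}

\begin{proposition}\label{propPair}
The group $G$ has an admissible pair $(E,R)$ with $R$ balanced. Moreover, either $R$ is abelian, or $n\geq p+2$ and $R=P_j$ for some $j\geq1$.
\end{proposition}
\begin{proof}
If $p=3$, take $E=P_{n-2}$ and $R=P_1$. For $n\geq5$ the statement follows from (ii)--(iv) and Lemma \ref{lemmaUniserial}, using $x\in P_{n-2}\setminus P_{n-1}$ and $y\in P_{n-3}\setminus P_{n-2}$ in condition (c). For $n=4$, the group $P_1=C_G(P_2)$ is abelian, of type $(3,3,3)$ or $(9,3)$ by (i). The same choice of $x$ and $y$ works, because $g$ does not centralize $P_2$ and $G=\langle g,y\rangle$.

From now on $p\geq5$. Suppose that $n\leq p+1$. Let $R$ be a maximal abelian normal subgroup, so that $C_G(R)=R$, and let $E=\{x\in R\mid x^p=1\}$. If $R\leq P_2$, then $E=R$ by (i). Otherwise $R$ is a maximal subgroup and $E\geq P_2$, so $E$ is not central in $G$. In both cases $C_G(E)=R$, and condition (a) holds. Also, $R$ is elementary abelian or isomorphic to $\Z/p^2\oplus(\Z/p)^{n-3}$, so it is balanced.

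Suppose that $n\geq p+2$. By (iii), $P_{n-p+1}=\{x\in P_1\mid x^p=1\}$. If this group is not abelian, it contains every abelian normal subgroup of $G$, and we take $E=R$ to be a maximal one. Otherwise put $E=P_{n-p+1}$ and $C=C_G(E)$. By (ii), $C\leq P_1$. Let $R=P_j$ be the largest of the $P_i$ such that $P_i\leq C$ and $[P_i,P_i]\leq E$. Then $[R,R]\leq E\leq Z(R)$, and $R$ is balanced by Lemma \ref{lemmaUniserial}. Furthermore
\begin{equation}\label{kernel}
R\text{ is the kernel of the action of $C$ on $R/E$.}
\end{equation}
Indeed, a larger kernel would contain $P_{j-1}$, and then $P_{j-1}/E$ would be abelian.

The elements outside $C$ satisfy (a). Let $g\in C\setminus R$, and let $\gamma$ be the endomorphism $x\mapsto gxg^{-1}-x$ of $\rr$. By \eqref{kernel} its image has exponent at least $p^2$. So there is $x\in p\rr\subset Z(R)$ such that $\gamma x$ has order $p$. If $\gamma\rr$ is not cyclic, there is also $y\in\rr$ such that $\gamma y$ lies in $E$ and is independent of $\gamma x$. Then $[g,x]=\gamma x$ and $[g,y]=\gamma y$, so (b) holds.

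It remains to exclude that $\gamma\rr$ is cyclic. In that case $\gamma^2=m\gamma$ for an integer $m$ divisible by $p$, so $(1+\gamma)^p-1$ is a unit multiple of $p\gamma$. Replacing $g$ by a power, we may assume that $\gamma\rr=\langle v_0\rangle$ has order exactly $p^2$. We still have $g\in C\setminus R$.

Fix $w\in G\setminus P_1$, and put $g_i=w^igw^{-i}$ and $v_i=w^iv_0w^{-i}$ for $0\leq i<p$. Then $g_i$ acts on $\rr$ by
$$
g_i\cdot x=x+\lambda_i(x)v_i ,
$$
where $\lambda_i\colon\rr\to\Z/p^2$ is onto and vanishes on $E$. The element $w$ permutes the $v_i$ and the $\lambda_i$ cyclically. The span $V$ of the $v_i$ has exponent $p^2$, so $pV\subset E$ and $\lambda_i(V)\subset p\Z/p^2$. By (ii), the element $g_0g_1\cdots g_{p-1}=(gw)^pw^{-p}$ is central. Therefore, for all $x\in\rr$,
\begin{equation}\label{telescope}
\sum_{i=0}^{p-1}\lambda_i(x_i)v_i=0,\qquad\text{where } x_i=(g_{i+1}\cdots g_{p-1})\cdot x\in x+V .
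\end{equation}

By Lemma \ref{lemmaUniserial}, $V/pV$ has dimension $p-1$. So the linear relations among the $v_i$ in $V/pV$ form a line in $\F_p^p$ which is invariant under the cyclic shift, namely the constant vectors. Hence \eqref{telescope} shows that all the $\lambda_i$ agree modulo $p$.

Again by Lemma \ref{lemmaUniserial}, the kernel of $\lambda=(\lambda_i)\colon\rr\to(\Z/p^2)^p$ is one of the $P_i$. It does not contain $p\rr$, so it is contained in $p\rr$, and $\lambda(\rr)$ has rank $p-1$. The $p$-torsion of $\lambda(\rr)$ is then a shift-invariant hyperplane in $(p\Z/p^2)^p$, so it consists of the vectors with sum zero. Choose $x$ with $\lambda(x)=(p,-p,0,\dots,0)$. For this $x$ all the $x_i$ lie in $x+E$, and \eqref{telescope} reads $pv_0=pv_1$. Thus $v_0\equiv v_1$ modulo $E$.

It follows that $g_0$ and $g_1$ act in the same way on $R/E$, so $h=g_0^{-1}g_1=[g^{-1},w]$ lies in $R$ by \eqref{kernel}. As $g\notin R$, (ii) shows that $h\notin P_{j+1}$. The common kernel of the $\lambda_i$ modulo $p$ is $w$-invariant of index $p$, so it is $P_{j+1}$. Hence $\lambda_0(h)$ and $\lambda_1(h)$ are units. But $g_0$ and $g_1=g_0h$ act in the same way on $h$, so $\lambda_0(h)v_0=\lambda_1(h)v_1$. Then $\langle v_0\rangle$ is $w$-invariant and $V$ is cyclic, a contradiction.
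\end{proof}

\section{Gradings on the truncated group algebra}\label{sec:gradings}

In this section $G$ is any finite $p$-group with an admissible pair $(E,R)$. Our aim is the following result.

\begin{theorem}\label{theoremGrading}
If $kH\cong kG$, there is a surjective algebra map $f\colon kH\to A_s$ such that $f(h)$ is homogeneous for the $G/R$-grading for every $h\in H$.
\end{theorem}

We start with the composite $f\colon kH\cong kG\to A_s$, and we only modify it by automorphisms of $A_s$ that preserve $I$. So at every stage
\begin{equation}\label{kerf}
\ker f=\kk^s,\qquad\text{where }\kk=f^{-1}(I).
\end{equation}
We descend along a chief series from $G$ to $R$. Let $N>N_1\geq R$ be normal subgroups with $|N:N_1|=p$, and assume that every $f(h)$ is homogeneous for the $G/N$-grading. We must achieve the same for $G/N_1$. The first subsection measures the failure by a derivation, and the second one removes this derivation.

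\subsection{Comparing two gradings}
Choose a homomorphism $N\to\F_p$ with kernel $N_1$, and a transversal of $N$ in $G$ that contains $1$. Extend the homomorphism to a function $\ell\colon G\to\F_p$ by $\ell(xg)=\ell(x)$, for $x\in N$ and $g$ in the transversal. Since $N/N_1$ is central in $G/N_1$, we have
$$
\ell(gg')=\ell(g)+\ell(g')+\kappa(gN,g'N)
$$
for a function $\kappa$ that vanishes when one of its arguments is trivial. Let $L$ be the linear operator $g\mapsto\ell(g)g$. It acts on the quotient of $kG$ by any $G/R$-homogeneous ideal, and we also write $\ell$ for the linear form $\varepsilon L$. For $u,v$ homogeneous of degrees $q,q'\in G/N$,
\begin{equation}\label{leibniz}
L(uv)=L(u)v+uL(v)+\kappa(q,q')uv .
\end{equation}
Our task is to turn every $f(h)$ into an eigenvector of $L$.

Define a linear map $\widetilde D\colon kH\to A_s$ by $\widetilde D(h)=\ell(f(h))f(h)-L(f(h))$. Equation \eqref{leibniz} and its image under $\varepsilon$ give
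$$
\widetilde D(ab)=\widetilde D(a)f(b)+f(a)\widetilde D(b).
$$
Hence $\widetilde D(\kk^s)\subset I^{s-1}$. By \eqref{kerf}, $\widetilde D$ induces a $G/N$-graded derivation $D\colon A_s\to A_{s-1}$, which satisfies
\begin{equation}\label{eigen}
(L+D)f(h)=\ell(f(h))f(h)\qquad\text{for all }h\in H.
\end{equation}
We regard $D$ as defined on $kG$, and write $D=D_0+\ad(a)+D_1$ as in Lemma \ref{lemmaDer}.

\begin{lemma}\label{lemmaJ2}
The derivations $D$ and $D_0$ take values in $J^2$.
\end{lemma}
\begin{proof}
Both $\ad(a)$ and $D_1$ take values in $J^2$, so it suffices to treat $D$. By \eqref{eigen}, $\varepsilon D=0$. It remains to check that $\mu D=0$ for the linear extension $\mu$ of every homomorphism from $G$ to the additive group of $k$.

The function $h\mapsto\mu(f(h))$ is a homomorphism. So, as above, $h\mapsto\mu(f(h))f(h)$ induces a $G/N$-graded derivation $D'\colon A_s\to A_{s-1}$, and $\varepsilon D'=\mu$. Write $D'=D'_0+\ad(a')+D'_1$ as in Lemma \ref{lemmaDer}. The forms $\varepsilon$ and $\ell$ vanish on $I$, and also on the image of $\ad(a')$ because $a'\in kN$. As $\ell$ is constant on the cosets of $R$, we get for $g\in G$
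$$
\ell(D'g)=\ell(D_0'g)=\ell(g)\,\varepsilon(D'_0g)=\ell(g)\mu(g)=\mu(Lg).
$$
Thus $\ell D'=\mu L$. Evaluating at $f(h)$ gives $\ell(f(h))\mu(f(h))=\mu(Lf(h))$, which means that $\mu(Df(h))=0$.
\end{proof}

A derivation with values in $J^2$ sends $J^i$ into $J^{i+1}$, so it is nilpotent. We combine this with the uniqueness of the Jordan decomposition, in the following form:
\begin{enumerate}
\item[(J)] Let $T$ and $L$ be elements of a $k$-algebra, each annihilated by a separable polynomial. If $T-L$ is nilpotent and commutes with $L$, then $T=L$.
\end{enumerate}

\subsection{Removing the derivation}

\begin{lemma}\label{lemmaGauge}
Let $\mathfrak b\subset J$ be a $G/R$-homogeneous ideal of $kG$, let $\partial$ be a nilpotent $G/R$-graded derivation of $kG/\mathfrak b$, and let $a\in kN$. There are a unit $u\in kN$ and an element $a'\in kN_1$ such that, on $kG/\mathfrak b$,
$$
\Ad(u)^{-1}\bigl(L+\partial+\ad(a)\bigr)\Ad(u)=L+\partial+\ad(a').
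$$
\end{lemma}
\begin{proof}
Let $B$ be the image of $kN$, and let $B=\bigoplus_{j\in\F_p}B_j$ be its decomposition into eigenspaces of $L$. Then $B_0$ is the image of $kN_1$. The operator $\nabla(b)=(L+\partial)(b)+ab$ on $B$ satisfies
$$
\nabla(ub)=\nabla(u)b+u\,(L+\partial)(b).
$$
Since $k$ is algebraically closed and $B$ is local, some generalized eigenspace $B^{(\nu)}$ of $\nabla$ contains a unit $u$. As $\partial$ is nilpotent and preserves $B_j$, the formula gives $uB_j\subset B^{(\nu+j)}$. But $B=\bigoplus_j uB_j$, so $B^{(\nu)}=uB_0$, and $a'=u^{-1}\nabla(u)$ lies in $B_0$. By \eqref{leibniz}, $L+\partial$ obeys the Leibniz rule whenever one of the two factors is in $B$. Applying this to $uxu^{-1}$ gives the stated identity.
\end{proof}

\begin{lemma}\label{lemmaStable}
We have $D_0(I)\subset I$ and $D(I)\subset I$.
\end{lemma}
\begin{proof}
Let $\hat I$ be the smallest $D_0$-stable ideal containing $I$. It is the union of the ideals $I_0=I$ and $I_{j+1}=I_j+D_0(I_j)$, so it is $G/R$-homogeneous and contained in $J$. The ideal $\hat I^2$ is also $D_0$-stable, and it contains the values of $D_1$. So $L+D=L+D_0+\ad(a)$ acts on $kG/\hat I^2$, and it is diagonalizable by \eqref{eigen}.

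By Lemma \ref{lemmaGauge} this operator is conjugate to $L+D_0+\ad(a')$ with $a'\in kN_1$. The derivation $D_0+\ad(a')$ is nilpotent and commutes with $L$, so it is zero on $kG/\hat I^2$ by (J). Therefore $D_0(I)\subset I+\hat I^2$. Then $I+\hat I^2$ is $D_0$-stable, so it equals $\hat I$. As $\hat I$ is nilpotent, $\hat I=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremGrading}]
By Lemma \ref{lemmaStable}, $\widetilde D(\kk)\subset I$, so $\widetilde D(\kk^s)=0$. Hence $\widetilde D$ induces a derivation of $A_s$ itself, which we still call $D$, and \eqref{eigen} holds in $A_s$. The graded part $D_0$ of $D$ is a nilpotent derivation of $A_s$ of level $0$, and $D-D_0-\ad(a)$ has level $t$.

The operator $T=L+D$ is $G/N$-graded, satisfies \eqref{leibniz}, and has all the $f(h)$ as eigenvectors. In particular it is diagonalizable. These properties persist when we replace $(f,T)$ by $(\alpha f,\alpha T\alpha^{-1})$, where $\alpha$ is a $G/N$-graded automorphism of $A_s$ that preserves $I$. So $T-L$ always remains a $G/N$-graded derivation.

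First take $\alpha=\Ad(u)^{-1}$, with $u$ given by Lemma \ref{lemmaGauge} for $\mathfrak b=I^s$. Then $T\equiv L+D_0+\ad(a')$ modulo operators of level $t$. Apply (J) in the algebra of operators of level $0$ modulo those of level $t$. We find that $T-L$ has level $t$.

Suppose now that $T-L$ has level $r\geq t$. Write $T-L=\sum_{j\in\F_p}D^{(j)}$, where $D^{(j)}$ shifts the $G/N_1$-degree by the central element $j\in\F_p\cong N/N_1$. Each $D^{(j)}$ is a derivation of level $r$, and $LD^{(j)}-D^{(j)}L=jD^{(j)}$. Put
$$
Y=\sum_{j\neq0}\frac{D^{(j)}}{j},\qquad \alpha=\sum_{i=0}^{p-1}\frac{Y^i}{i!}.
$$
If $i+i'\geq p$, then $Y^i(b)Y^{i'}(b')\in I^{pt}=0$ for all $b,b'\in A_s$. So $\alpha$ is a $G/N$-graded automorphism. Modulo operators of level $r+1$,
$$
\alpha T\alpha^{-1}\equiv T+YL-LY=L+D^{(0)} .
$$
By (J) again, $\alpha T\alpha^{-1}-L$ has level $r+1$.

After finitely many steps $T=L$. Every $f(h)$ is then homogeneous for $G/N$ and an eigenvector of $L$, so it is homogeneous for $G/N_1$. This completes the induction.
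\end{proof}

\section{Uniqueness of the group}\label{sec:uniqueness}

Let $G$ be a group of maximal class and order at least $p^4$. Fix $(E,R)$ as in Proposition \ref{propPair}, and let $H$ be a group with $kH\cong kG$. The first subsection reduces the problem to a question on connected components. The other two answer it, for $R$ abelian and for $R$ non-abelian.

\subsection{Two Frobenius maps}
The Lie algebra $R_W=W\otimes_\Z\rr$ is a group under \eqref{baer}. It contains $R$, and $G$ acts on it $W$-linearly. Define
$$
G_W=(R_W\rtimes G)/\{(r^{-1},r)\mid r\in R\}.
$$
Then $G_W=R_WG$ and $R_W\cap G=R$. The Frobenius of $W$ induces an automorphism $F$ of $G_W$ whose fixed group is $G$.

Let $\bar\omega\colon kR\to R_W/pR_W$ be the $k$-linear map with $\bar\omega(r)=r$ for $r\in R$. By Proposition \ref{propRetraction}, $\bar\omega$ vanishes on $\mm^2kR$, and there is a $G$-equivariant homomorphism
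$$
\rho\colon 1+\rad(kR/\mm^skR)\to R_W
$$
which is the identity on $R$ and is congruent to $\bar\omega$ modulo $pR_W$.

Take $f$ as in Theorem \ref{theoremGrading}. Every $f(h)$ has the form $ug$, with $u\in1+\rad(kR/\mm^skR)$ and $g\in G$. The properties of $\rho$ show that $\psi(h)=\rho(u)g$ is well defined, and that $\psi\colon H\to G_W$ is a homomorphism. Put $S=\psi^{-1}(R_W)$.

\begin{lemma}\label{lemmaEmbedding}
The map $\psi$ is injective, $G_W=R_W\psi(H)$, and $W\otimes\psi(S)\to R_W$ is an isomorphism of Lie algebras.
\end{lemma}
\begin{proof}
As $f$ is onto, every element of $G/R$ is the degree of some $f(h)$, and $f(S)$ spans $kR/\mm^skR$. The first fact gives $G_W=R_W\psi(H)$, and also $|S|=|R|$ because $|H|=|G|$. The second shows that $\psi(S)$ spans $R_W/pR_W$ over $k$, and hence spans $R_W$ over $W$. The subgroup $\psi(S)$ is a Lie subring, so we have a surjection of Lie algebras $W\otimes\psi(S)\to R_W$. Comparing lengths over $W$, we see that it is bijective and that $|\psi(S)|=|S|$.
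\end{proof}

Let $F'$ be the automorphism $F\otimes1$ of $R_W=W\otimes\psi(S)$. It commutes with conjugation by $\psi(H)$. So it extends to an automorphism of $G_W$ by $F'(x\psi(h))=F'(x)\psi(h)$, and its fixed group is $\psi(H)$.

Let $\A$ be the group of automorphisms of $G_W$ that restrict to $W$-linear automorphisms of $R_W$ and induce the identity on $G_W/R_W$. Then
$$
\sigma=F'F^{-1}\in\A .
$$
An element $\beta\in\A$ is given by its restriction to $R_W$, which lies in $W\otimes\End_\Z(\rr)$, and by the elements $\beta(g)g^{-1}\in R_W$ for $g\in G$. In Witt coordinates these data make $\A$ an affine algebraic group over $k$. It is defined over $\F_p$, with Frobenius map $\beta\mapsto F\beta F^{-1}$. Let $\A^0$ be its identity component.

\begin{lemma}\label{lemmaLang}
If $\sigma\in\A^0$, then $G\cong H$.
\end{lemma}
\begin{proof}
By Lang's theorem \cite{Lang}, every element of the connected group $\A^0$ has the form $\beta^{-1}(F\beta F^{-1})$. Writing $\sigma$ in this way, we get $F'=\beta^{-1}F\beta$. So $\beta$ maps the fixed group $\psi(H)$ of $F'$ onto the fixed group $G$ of $F$.
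\end{proof}

\subsection{The abelian case}

\begin{lemma}\label{lemmaAbelian}
If $R$ is abelian, then $\A$ is connected.
\end{lemma}
\begin{proof}
Consider the endomorphisms $\beta$ of $G_W$ that are $W$-linear on $R_W$ and induce the identity on $G_W/R_W$. They correspond bijectively to the cocycles $g\mapsto\beta(g)g^{-1}$ in $Z^1(G,R_W)=W\otimes Z^1(G,R)$. In Witt coordinates this module is an affine space, and the automorphisms form an open subset of it. So $\A$ is irreducible.
\end{proof}

\subsection{The non-abelian case}
Assume now that $R$ is not abelian, and put $Z=[R_W,R_W]$.

\begin{lemma}\label{lemmaUnipotent}
The automorphism $\sigma$ is unipotent on $R_W$ and is the identity on $Z$.
\end{lemma}
\begin{proof}
Here $n\geq p+2$ and $R=P_j$. For $i\geq j$ put $V_i=W\otimes P_i\subset R_W$. Then $V_{i+1}$ is spanned by the elements $gxg^{-1}-x$ with $g\in G_W$ and $x\in V_i$. By induction, $\sigma$ preserves every $V_i$. It acts on the line $V_i/V_{i+1}$ by a scalar $\nu_i\in k^\times$, for $j\leq i<n$.

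Let $w\in G\setminus P_1$. For $j\leq i\leq n-2$, the map $x\mapsto wxw^{-1}-x$ induces an isomorphism $V_i/V_{i+1}\to V_{i+1}/V_{i+2}$. The element $\sigma(w)\in R_Ww$ induces the same isomorphism, because $[R_W,V_i]\subset V_{i+2}$. So all the $\nu_i$ are equal to a single scalar $\nu$. The bracket is a non-zero $\sigma$-equivariant map $(R_W/pR_W)^{\otimes2}\to Z$ of $k$-vector spaces. Hence $\nu^2=\nu$, and $\nu=1$.

Let $x,y\in S$. Since $S$ has class at most $2$ and $f(S)$ spans $kR/\mm^skR$, the unit $[f(x),f(y)]$ is central in this algebra. By Lemma \ref{lemmaCartier}, $F$ fixes $[\psi(x),\psi(y)]$. So does $F'$, and these elements span $Z$ over $W$. Thus $\sigma$ is the identity on $Z$.
\end{proof}

We now join $\sigma$ to the identity by a Cayley transform.

\begin{lemma}\label{lemmaCayley}
We have $\sigma\in\A^0$.
\end{lemma}
\begin{proof}
Sums and scalar multiples below are taken in the Lie algebra $R_W$, and products in the group $G_W$. For $g\in G_W$ put
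$$
a(g)=\tfrac12\bigl(\sigma(g)g^{-1}\bigr)\in R_W,\qquad m(g)=a(g)\,g .
$$
Then $g=(-a(g))\,m(g)$ and $\sigma(g)=a(g)\,m(g)$. Given $g$ and $g'$, put $a=a(g)$, $a'=m(g)a(g')m(g)^{-1}$ and $z=\frac12[a,a']\in Z$. By \eqref{baer},
$$
gg'=(-a-a')\,z\,m(g)m(g'),\qquad \sigma(gg')=(a+a')\,z\,m(g)m(g').
$$
Therefore $a(gg')=a+a'$ and $m(gg')=z\,m(g)m(g')$.

For $c\in W$ define a map $\alpha_c\colon G_W\to G_W$ by $\alpha_c(g)=(c\,a(g))\,m(g)$. The formulas above give
\begin{equation}\label{defect}
\alpha_c(g)\,\alpha_c(g')=\bigl((c^2-1)z\bigr)\,\alpha_c(gg').
\end{equation}
Since $\sigma$ fixes $Z$, which is central in $R_W$, we also have $\alpha_c(z'g)=z'\alpha_c(g)$ for $z'\in Z$. For $x\in R_W$, equation \eqref{baer} gives $a(x)=\frac12(\sigma x-x)-\frac14[\sigma x,x]$ and $m(x)=\frac12(\sigma x+x)$, and then
$$
\alpha_c(x)=x+\tfrac{1+c}2(\sigma-1)x .
$$
So $\alpha_c$ is $W$-linear and unipotent on $R_W$. By \eqref{defect} it induces an automorphism of $G_W/Z$, and hence it is a bijection of $G_W$.

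The factor $(c^2-1)z$ in \eqref{defect} is the same for $c$ and $-c$. It follows that $\beta_c=\alpha_c\alpha_{-c}^{-1}$ is a homomorphism, and so $\beta_c\in\A$. Clearly $\beta_0=1$. Also $\beta_1=\sigma$, because $\alpha_1=\sigma$ and $\alpha_{-1}=1$. The restriction of $\beta_c$ to $R_W$ is a polynomial in $c$, since $\sigma-1$ is nilpotent there. Finally, $m=\alpha_0$ is bijective and
$$
\beta_c(m(g))=\beta_c(c\,a(g))\,(c\,a(g))\,m(g).
$$
Letting $c$ run over the Teichm\"uller representatives of $k$, we obtain a morphism from the affine line to $\A$ whose image contains $1$ and $\sigma$.
\end{proof}

\begin{theorem}\label{theoremOdd}
Let $p$ be odd and let $G$ be a $p$-group of maximal class and order at least $p^4$. If $kG\cong kH$, then $G\cong H$.
\end{theorem}
\begin{proof}
We have $\sigma\in\A^0$, by Lemma \ref{lemmaAbelian} if $R$ is abelian and by Lemma \ref{lemmaCayley} otherwise. Now apply Lemma \ref{lemmaLang}.
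\end{proof}

\appendix
\section{A retraction of the unit group}\label{app:retraction}

In both appendices $R$ is a finite $p$-group, and $E$ is an elementary abelian subgroup with $[R,R]\leq E\leq Z(R)$. Let $\Delta$ be the augmentation ideal of $WR$, and let $\omega\colon WR\to R_W$ be the $W$-linear map with $\omega(r)=r$. Its reduction modulo $p$ is $\bar\omega$. From \eqref{baer} we get, by bilinearity,
\begin{equation}\label{omega}
\omega(uv)=\varepsilon(v)\omega(u)+\varepsilon(u)\omega(v)+\tfrac12[\omega(u),\omega(v)].
\end{equation}
So $\omega$ restricts to a homomorphism $1+\Delta\to R_W$. In general it is not trivial on $1+p\Delta$, and we correct it by means of the integral logarithm.

Let $\mathcal T$ be the free $W$-module on the conjugacy classes of $R$, seen as a quotient of $WR$. Define an additive map $\Phi\colon\mathcal T\to\mathcal T$ by $\Phi(cr)=F(c)r^p$, for $c\in W$ and $r\in R$. We use two facts from \cite[Theorems 2.8 and 6.2]{Oliver}: the logarithm series defines a homomorphism $\log\colon1+\Delta\to\mathcal T\otimes\Q$, and
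$$
\Gamma=\log-\tfrac1p\,\Phi\circ\log
$$
takes values in $\mathcal T$. They apply here because each element of $WR$ has its coefficients in a finite unramified extension of $\Z_p$.

\begin{proposition}\label{propRetraction}
The map $\bar\omega$ vanishes on $\mm^2kR$. If $R$ is balanced, there is an $\operatorname{Aut}(R)$-equivariant homomorphism $\rho\colon1+\rad(kR)\to R_W$ such that:
\begin{enumerate}[\rm (a)]
\item $\rho(r)=r$ for $r\in R$,
\item $\rho\equiv\bar\omega$ modulo $pR_W$, and
\item $\rho$ is trivial on $1+\mm^skR$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M$ be the augmentation ideal of $WE$. As $E$ is central, \eqref{omega} gives $\omega(M^2WR)=0$. This proves the first statement. If $p\rr=0$, we can take $\rho=\bar\omega$.

Assume then that $\rr\cong(\Z/p^{d+1})^a\oplus(\Z/p^d)^b$, with $d,a\geq1$ and $a+b\leq p-1$. For $0\neq r\in\rr$, let $h(r)$ be the largest $h$ such that $r\in p^h\rr$. We claim that
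\begin{equation}\label{height}
h(pr)=h(r)+1\qquad\text{if }pr\neq0 .
\end{equation}
Write $r=p^hr_0$ with $h=h(r)$ and $r_0\notin p\rr$. If $0\neq pr\in p^{h+2}\rr$, then $h+1<d$, so the kernel of $p^{h+1}$ on $\rr$ lies in $p\rr$. This forces $r_0\in p\rr$, a contradiction.

Define an additive map $\xi\colon WR\to pR_W$ by
$$
\xi(cr)=\bigl(F^{-1}(c)+F^{-2}(c)+\dots+F^{-h(r)}(c)\bigr)\otimes r ,
$$
with value $0$ when $h(r)=0$ or when $r$ is the identity of $R$. Non-central elements have $h(r)=0$, so $\xi$ factors through $\mathcal T$. For all $x\in WR$,
\begin{equation}\label{xi}
\xi(\Phi x)-p\,\xi(x)=p\,\omega(x).
\end{equation}
Indeed, for $x=cr$ this follows from \eqref{height} if $pr\neq0$, and all three terms vanish if $pr=0$.

Since $pR_W$ is central, $\tilde\rho(u)=\omega(u)+\xi(\Gamma u)$ defines an equivariant homomorphism $1+\Delta\to R_W$. Let $u=1+px$ with $x\in\Delta$. Then $\log u=px'$ with $x'\in x+\Delta^2$, and $p\,\omega(\Delta^2)=0$ by \eqref{omega}. So \eqref{xi} gives
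$$
\xi(\Gamma u)=\xi(px'-\Phi x')=-p\,\omega(x')=-\omega(u).
$$
Hence $\tilde\rho$ is trivial on $1+p\Delta$, and it induces a homomorphism $\rho$ on $1+\rad(kR)$. Property (b) is clear. Property (a) holds because $\log$ vanishes on elements of finite order.

To prove (c), let $u=1+x$ with $x\in M^sWR$. The rank of $E$ is at most $p-1$, and $(e-1)^p\in p(e-1)WE$ for $e\in E$. So $M^j\subset pM^{j-p+1}$ whenever $j>(p-1)^2$. In particular $M^{2s}\subset pM^s$. Thus $x^i\in p^{i-1}M^sWR$ for all $i\geq1$, and $\log u\in M^sWR$. Moreover $\Phi(M\,WR)=0$, because $(er)^p=r^p$. So $\Gamma u=\log u$, while $\omega(u)=0$. It remains to check that $\xi(cy)=0$ for $c\in W$ and
$$
y=(e_1-1)\cdots(e_s-1)r,\qquad e_i\in E,\ r\in R.
$$

If $pr\neq0$, then $h$ is constant on $Er$ by \eqref{height}. So $\xi(cy)$ is a multiple of $\omega(y)=0$.

If $pr=0$, then $Er$ lies in the $\F_p$-vector space $\Omega=\{v\in\rr\mid pv=0\}$. The function $h$ equals $d$ on the non-zero elements of $p^d\rr$, and $d-1$ on $\Omega\setminus p^d\rr$. Let $\eta_1,\dots,\eta_b$ be linear forms on $\Omega$ whose common kernel is $p^d\rr$. Using $\omega(y)=0$ again, we find that $\xi(cy)=F^{-d}(c)\otimes\phi(y)$, where $\phi$ is the linear extension of the function
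$$
v\longmapsto \prod_{i=1}^b\bigl(1-\eta_i(v)^{p-1}\bigr)\,v .
$$
This function is polynomial of degree at most $1+(p-2)(p-1)<s$. As $\phi(y)$ is one of its $s$-fold finite differences, $\phi(y)=0$.
\end{proof}

\section{Logarithmic derivatives and commutators}\label{app:cartier}

Let $V=R/Z(R)$, an elementary abelian group. The commutator is a bilinear map $V\times V\to E$, and the bracket of $R_W$ factors through its extension $(k\otimes V)^2\to k\otimes E\subset R_W$. In particular $[\bar\omega(u),\bar\omega(u')]$ is a well-defined element of $R_W$.

\begin{lemma}\label{lemmaCartier}
Let $u$ and $u'$ be units of augmentation $1$ in $kR/\mm^3kR$ such that $[u,u']$ is central. Then $[\bar\omega(u),\bar\omega(u')]$ is fixed by $F$.
\end{lemma}
\begin{proof}
Let $\tau\colon kV\to k$ be the coefficient of the identity in the group algebra of $V$. If $\bar u=\sum_v a_vv$ is the image of $u$ in $kV$, define
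$$
\delta(u)=\bar u^{-1}\sum_v a_v\,v\otimes v=\sum_v v\otimes\delta_v(u)\ \in\ kV\otimes_{\F_p}V,
$$
where $\delta_v(u)\in k\otimes V$. Then $\varepsilon\delta(u)$ is the image of $\bar\omega(u)$ in $k\otimes V$, and $\tau\delta(u)=\delta_1(u)$. Extend the bracket $kV$-bilinearly, and put
$$
\Theta=[\delta(u),\delta(u')]\in kV\otimes E .
$$
We have $\varepsilon\Theta=[\bar\omega(u),\bar\omega(u')]$. The lemma follows from the two equalities $\tau\Theta=\varepsilon\Theta$ and $\tau\Theta=F(\varepsilon\Theta)$, which we prove in turn.

Consider the $kR$-linear map $\chi\colon\mm kR/\mm^2kR\to kV\otimes E$ with $\chi((e-1)r)=\bar r\otimes e$. From $rr'-r'r=([r,r']-1)r'r$ we get $\chi(uu'-u'u)=\bar u\bar u'\Theta$ by bilinearity. So $\Theta=\chi(x)$, where $x=[u,u']-1$. Write $x=\sum_r x_rr$, where $x_r\in\mm/\mm^3$ and $r$ runs over a transversal of $E$ in $R$. As $x$ is central, $([r',r]-1)x_r=0$ for all $r'\in R$. By \eqref{cancel}, $x_r\in\mm^2/\mm^3$ unless $r\in Z(R)$. Hence $\Theta\in k\cdot1\otimes E$, and $\tau\Theta=\varepsilon\Theta$.

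For $\eta\in\Hom(V,\F_p)$, let $\partial_\eta$ be the derivation $v\mapsto\eta(v)v$ of $kV$, and put
$$
b_\eta=\bar u^{-1}\partial_\eta(\bar u)=\sum_v\eta(\delta_v(u))\,v .
$$
These derivations commute, so $\partial_\eta b_{\eta'}=\partial_{\eta'}b_\eta$. In other words $\eta(v)\eta'(\delta_v(u))=\eta'(v)\eta(\delta_v(u))$ for all $\eta$ and $\eta'$. Thus $\delta_v(u)$ is a multiple of $v$ whenever $v\neq1$. The same holds for $u'$, and therefore
$$
\tau\Theta=\sum_v[\delta_v(u),\delta_{v^{-1}}(u')]=[\delta_1(u),\delta_1(u')].
$$
The operator $\partial_\eta+b_\eta$ is conjugate to $\partial_\eta$ by multiplication by $\bar u$, so it equals its own $p$-th power. Jacobson's formula $(\partial+b)^p=\partial^p+b^p+\partial^{p-1}(b)$ now gives Cartier's identity
$$
b_\eta=b_\eta^p+\partial_\eta^{p-1}(b_\eta).
$$
Since $\tau\partial_\eta=0$ and $b_\eta^p=\varepsilon(b_\eta)^p$, we obtain $\tau(b_\eta)=\varepsilon(b_\eta)^p$ for every $\eta$. This means that $\delta_1(u)=F(\varepsilon\delta(u))$, and likewise for $u'$. So $\tau\Theta=F(\varepsilon\Theta)$.
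\end{proof}

\end{document}
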